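\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{conjecture}[theorem]{\indent\sc Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{\indent\sc Question}
\newtheorem{problem}[theorem]{\indent\sc Problem}
\numberwithin{equation}{section}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\bz}{\bar\zeta}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\wh}{\widehat}
\begin{document}

\title[Plurisubharmonic functions and linearization]
{Plurisubharmonic functions of polynomial growth and linearization along a hypersurface with flat normal bundle}
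\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a compact K\"ahler hypersurface with topologically trivial normal bundle in an arbitrary complex manifold.
We prove that the line bundle $[Y]$ is semi-positive if and only if it is unitary flat near $Y$, as conjectured by Koike and Ogawa.
Flatness already follows from the existence of a semi-positive singular metric whose generic Lelong number along $Y$ is less than one.
We deduce this from an extension of Ueda's growth theorem to his class $(\gamma)$: in that class, every plurisubharmonic function of polynomial growth on a deleted neighborhood of $Y$ is bounded from above near $Y$.
No arithmetic condition is imposed on the normal bundle.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold and $Y\subset X$ a compact connected non-singular hypersurface of dimension $d\geq1$.
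Throughout the paper, $Y$ is K\"ahler and its normal bundle $N$ is topologically trivial, hence unitary flat.
The manifold $X$ need not be compact or K\"ahler.
We call the pair $(Y,X)$ {\it linearizable} if the line bundle $[Y]$ is unitary flat on some neighborhood of $Y$.
In that case $[Y]$ is {\it semi-positive}: it has a $C^\infty$ Hermitian metric with semi-positive curvature.
The converse is the following conjecture.

\begin{conjecture}\label{conj}
If $[Y]$ is semi-positive, then $(Y,X)$ is linearizable.
\end{conjecture}

This is the case $L=[Y]$ of \cite[Conjecture 1.1]{K3}.
For surfaces it is due to Koike and Ogawa \cite{KO}; see \cite[\S 2]{CFSTZ} for its recent status.
We prove it in a stronger form, which allows singular metrics.

\begin{theorem}\label{thm:sp}
The following are equivalent.\\
$(i)$ $(Y,X)$ is linearizable.\\
$(ii)$ $[Y]$ is semi-positive.\\
$(iii)$ On some neighborhood of $Y$, the bundle $[Y]$ has a singular Hermitian metric with semi-positive curvature current whose generic Lelong number along $Y$ is less than $1$.
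\end{theorem}

Lelong numbers are normalized so that the singular metric defined by the canonical section of $[Y]$ has Lelong number $1$ along $Y$.

Theorem \ref{thm:sp} is a consequence of a result in Ueda theory \cite{U}.
The {\it type} $n(Y,X)\in\{1,2,\dots,\infty\}$ is the supremum of the integers $m$ for which $Y$ has local defining functions $y_j$ with
\begin{equation}\label{eq:type}
t_{jk}y_k=y_j+O(y_j^{m+1}),\qquad t_{jk}\in\mathrm U(1).
\end{equation}
Ueda's class $(\alpha)$ consists of the pairs of finite type, class $(\beta)$ of the linearizable pairs, and class $(\gamma)$ of all the others.
A pair of class $(\gamma)$ is thus linearizable to every finite order, but small divisors make the linearization diverge.
Such pairs exist \cite[\S 5.4]{U}.
For curves, Ueda determined how slowly a plurisubharmonic function can grow toward $Y$ in class $(\alpha)$.
His method needs a non-zero obstruction class, and so it says nothing about class $(\gamma)$.
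Our main theorem covers this class.

\begin{theorem}\label{thm:main}
Assume that $(Y,X)$ is not linearizable.
Let $V$ be a neighborhood of $Y$, and let $\psi$ be a plurisubharmonic function on $V\setminus Y$ such that
\[
\psi\leq C\dist(\cdot,Y)^{-\tau}
\]
near $Y$, for some real numbers $C$ and $0\leq\tau<n(Y,X)$.
Then $\psi$ is bounded from above near $Y$, and hence extends plurisubharmonically to $V$.
\end{theorem}

In class $(\gamma)$ every exponent $\tau$ is allowed.
Note that $\psi$ is not required to be continuous or to tend to $+\infty$ along $Y$.
For curves it follows that the growth of plurisubharmonic functions determines both the class and the type.

\begin{corollary}\label{cor:exponent}
Let $X$ be a surface.
Let $\tau(Y,X)$ be the infimum of the numbers $\tau>0$ for which some deleted neighborhood of $Y$ carries a plurisubharmonic function that is at most $C\dist(\cdot,Y)^{-\tau}$ and is unbounded from above near $Y$.
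Then
\[
\tau(Y,X)=\begin{cases}
n(Y,X)&\text{in class }(\alpha),\\
0&\text{in class }(\beta),\\
\infty&\text{in class }(\gamma).
\end{cases}
\]
\end{corollary}

\begin{corollary}\label{cor:compact}
Let $X$ be compact and connected.
Then either $[Y]$ is semi-positive, or the integration current along $Y$ is the only closed positive current in its Bott--Chern class.
\end{corollary}

Let us compare these statements with earlier work.
For curves of finite type, Theorem \ref{thm:main} is contained in \cite[Theorem 2]{U}, where $\psi$ is even shown to be constant near $Y$.
Koike \cite{K1} deduced that $[Y]$ is not semi-positive in that case.
In higher dimension he proved that semi-positivity implies $n(Y,X)\geq3$ \cite[Theorem 1.6]{K3}; see also \cite{W} for obstructions of finite order.
Conjecture \ref{conj} was proved by Brunella \cite{B} for general nine-point blow-ups of the plane, by Koike \cite[Corollary 1.5]{K5} for compact K\"ahler $X$, and by Ohsawa for compact surfaces (see \cite[\S 1]{K5}).
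These results concern smooth metrics and use the compactness of $X$.
In class $(\gamma)$, Koike and Ogawa \cite{KO} treated certain foliated neighborhoods of elliptic curves by means of one-dimensional dynamics, and Koike and Takakura \cite{KT} studied pseudoconvex neighborhoods in Ueda's example.
Theorem \ref{thm:sp} also proves \cite[Conjecture 5.2]{K3}, and it answers the question raised at the beginning of \cite[\S 5]{K3}: no pair of class $(\gamma)$ has $[Y]$ semi-positive.

The main part of the proof is the case of infinite type, where we linearize the pair by an iteration.
The iteration runs in the usual way until $N$ comes abnormally close to a torsion point, say of order $q$.
At such a resonance, a deleted neighborhood of $Y$ is fibered by almost holomorphic $q$-sheeted coverings of $Y$.
Their failure to be holomorphic is a vector-valued holomorphic function $G$ of one variable.
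Averaging $\psi$ and $\db\psi$ over the fibers gives a subharmonic function $u$ and a function $f$ which satisfy, roughly,
\[
|f|\approx|G|\,|\nabla u|,\qquad|\nabla f|\lesssim|G|\,\Delta u.
\]
Where $\Delta u$ has little mass, these relations separate the large values of $|G|$ from the small ones by a set of small analytic capacity.
Here we use Tolsa's theorem \cite{T}.
By the maximum principle, such a separation is impossible unless $G$ is about as small as the small divisor itself, and then the iteration can continue.
The argument was suggested by P\'erez-Marco's description of non-linearizable germs by invariant continua \cite{P}, although no foliation is available here.

In \S 2 we introduce coordinates and collect some facts on plurisubharmonic functions and analytic capacity.
In \S 3 we treat the finite type case and then carry out the linearization.
The results stated above are deduced in \S 4, and \S 5 lists some remaining problems.

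\section{Preliminaries}

\subsection{Tubes and Ueda theory}

Fix a K\"ahler form $\omega$ on $Y$ and a flat metric on $N$.
Let $z$ denote local coordinates of $Y$, and $w$ the fiber coordinate of $N$ in a local flat unit frame.
The symbols $d_z=\partial+\db$ denote differentiation along $Y$ with the fiber coordinate fixed.
The corresponding operators of $X$ are written $\partial_X,\db_X$.
The parts of type $(1,0)$ and $(0,1)$ of a $1$-form $\alpha$ on $Y$ are written $\alpha'$ and $\alpha''$.

A {\it tube of radius $r$} is a $C^\infty$ open embedding of $\{|w|<r\}\subset N$ into $X$ which is holomorphic on each fiber and induces the identity on $Y$ and on its normal bundle.
For surfaces such coordinates are used in \cite[\S 4]{CFSTZ}.
They exist in every dimension.
Indeed, the diagonal has a Stein neighborhood in $Y\times\overline Y$, and this Stein manifold has a holomorphic tubular neighborhood in $X\times\overline Y$ by \cite{S} and \cite{DG}.
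It suffices to project the fibers over the diagonal to $X$.

Local holomorphic coordinates $(x,y)$ of $X$ are holomorphic in $w$, and we may take $x=z+O(w)$ and $y=w+O(w^2)$.
Solving $\bar Z_jx=\bar Z_jy=0$, we find after shrinking the tube that $T^{0,1}X$ is spanned by $\partial_{\bar w}$ and by vector fields
\[
\bar Z_j=\partial_{\bar z_j}+\sum_kA_j^k\,\partial_{z_k}+B_j\,w\partial_w,
\]
where $A$ and $B$ are holomorphic in $w$ and vanish at $w=0$.
We consider only tubes on which this holds.
We regard $A$ as a map from $(1,0)$-forms to $(0,1)$-forms and $B$ as a $(0,1)$-form.
A function $h$ which is holomorphic on the fibers is then holomorphic on $X$ if and only if
\[
Dh:=\db h+A\,\partial h+B\,w\partial_wh=0 .
\]
Suppose that $w$ is replaced by $we^h$, where $h$ is holomorphic on the fibers and vanishes on $Y$.
Then $D$ and $A$ are unchanged as objects on $X$, and $B$ becomes $B+Dh$.
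If $B=0$, then $w$ is holomorphic and $(Y,X)$ is linearizable.

The bracket $[\bar Z_j,\bar Z_k]$ is of type $(0,1)$ and has no component along $\partial_{\bar z}$ or $\partial_{\bar w}$, so it vanishes. In particular
\begin{equation}\label{eq:int}
\bar Z_jB_k=\bar Z_kB_j .
\end{equation}

\begin{lemma}\label{lem:type}
Fix a tube. Then $n(Y,X)\geq m$ if and only if there is a function $h=\sum_{0<k<m}h_kw^k$, with $h_k$ a smooth section of $N^{-k}$, such that $B+Dh=O(w^m)$.
\end{lemma}

\begin{proof}
Let $y_j$ satisfy (\ref{eq:type}).
The functions $(y_j/w)|_Y$ are holomorphic and have a globally defined modulus, so they are locally constant.
After division by these constants, the functions $f_j=\log(y_j/w)$ vanish on $Y$ and satisfy $B+Df_j=0$ and $f_j-f_k=O(w^m)$.
Let $h$ be their common Taylor polynomial of degree $m-1$.

Conversely, we may assume $B=O(w^m)$.
Write a local defining function as $y=we^f$ with $f=f_kw^k+O(w^{k+1})$.
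If $k<m$, then $Df=-B$ gives $\db f_k=0$, and replacing $y$ by $y\exp(-f_k(x)y^k)$ increases $k$.
We end with $y=w+O(w^{m+1})$, which gives (\ref{eq:type}).
\end{proof}

\subsection{The Levi form in a tube}\label{sec:levi}

Let $\zeta=t+\ii\vartheta$ be $\log w$, or any other local coordinate which is holomorphic on the fibers, and put $G=D\zeta$.
Then $T^{0,1}X$ is spanned by $\partial_{\bz}$ and the fields
$\bar Z_j=\partial_{\bar z_j}+\sum_k A^k_j\partial_{z_k}+G_j\partial_\zeta$,
and (\ref{eq:int}) holds for $G$.

Let $\psi$ be a bounded plurisubharmonic function and $L=\partial_X\db_X\psi$.
Write
\[
\db_X\psi=\alpha+\varphi\,d\bz,\qquad\varphi=\psi_{\bz},
\]
where $\alpha$ is a $1$-form along $Y$.
Adding the conjugate form, and evaluating on $Z_j$ and $\bar Z_j$, we obtain
\begin{equation}\label{eq:alpha}
\alpha+\bar\alpha=d_z\psi,\qquad
\alpha'+\bar A\alpha''=-\bar G\varphi,\qquad
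\alpha''+A\alpha'=\sum_j(\bar Z_j\psi)\,d\bar z_j .
\end{equation}
In coordinates $z$ which are orthonormal at the point considered, put
\[
a=\psi_{\zeta\bz},\quad b=\partial_\zeta\alpha,\quad
c=\sum_jL(Z_j,\bar Z_j),\quad
\tr d_z\alpha=\sum_jd_z\alpha(\partial_{z_j},\partial_{\bar z_j}).
\]
These are linear combinations of coefficients of $L=d\db_X\psi$.
They are therefore measures, and $a,c\geq0$.
Pointwise inequalities between them refer to their densities with respect to $a+c$.
The first identity in (\ref{eq:alpha}) gives
\begin{equation}\label{eq:closed}
d_z\varphi=\partial_{\bz}\alpha+\bar b,\qquad
d_za=\partial_{\bz}b+\partial_\zeta\bar b .
\end{equation}

\begin{lemma}\label{lem:levi}
Where $|A|$ is small, we have
\begin{align*}
\tr d_z\alpha&=c-|G|^2a+O(|A|)(c+|G|^2a),\\
|b''|&\leq\sqrt{ac}+O(|A|)(\sqrt{ac}+|G|a),\\
|b'|&\leq|G|a+O(|A|)(\sqrt{ac}+|G|a).
\end{align*}
If the foliation $\{\zeta=\mathrm{const}\}$ and the form $d\zeta$ are globally defined, and $\chi\geq0$ is a compactly supported test function with $d_z\chi=0$, then
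\begin{equation}\label{eq:c}
\int\chi\,c\leq\bigl(1+O(\sup|A|)\bigr)\int\chi\,|G|^2a .
\end{equation}
Here the volume form is $\omega^d\,dt\,d\vartheta$, and the supremum is taken over the support of $\chi$.
\end{lemma}

\begin{proof}
Write $\partial_{z_j}=P_j+\bar Q_j$, with $P_j,Q_j$ of type $(1,0)$ on $X$.
The definition of $\bar Z_j$ gives $P=Z-\bar AQ$ and $Q=-AP-G\partial_\zeta$.
Moreover
\begin{gather*}
d_z\alpha(\partial_{z_j},\partial_{\bar z_j})=L(P_j,\bar P_j)-L(Q_j,\bar Q_j),\\
b(\partial_{\bar z_j})=L(\partial_\zeta,\bar P_j),\qquad
b(\partial_{z_j})=L(\partial_\zeta,\bar Q_j).
\end{gather*}
The pointwise statements follow from the Cauchy--Schwarz inequality for $L$.
Since $\omega$ is closed, $\int\chi\tr d_z\alpha=0$, which gives (\ref{eq:c}).
\end{proof}

\subsection{Normalization of a plurisubharmonic function}

The growth condition is used only through the next lemma. Here $t=\log|w|$.

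\begin{lemma}\label{lem:norm}
Let $\psi$ be plurisubharmonic on $V\setminus Y$, unbounded from above near $Y$, and at most $C\dist(\cdot,Y)^{-\tau}$.
Let $\tau'>\tau\geq 0$.
There is a constant $K$, depending only on $Y,\omega,\tau'$, with the following property.
For every tube there are numbers $t_j\to-\infty$ and plurisubharmonic functions $\psi_j$ on $\{-\infty<t<t_j+1\}$ such that\\
$(i)$ $\psi_j=0$ for $t\geq t_j$, and $0\leq\psi_j\leq Ke^{\tau'(t_j-t)}$ everywhere;\\
$(ii)$ the mean of $\psi_j$ over $\{t=t_j-2\}$ is at least $1/K$.
\end{lemma}

\begin{proof}
Let $M(t)$ be the maximum of $\psi$ on $\{|w|=e^t\}$.
It is convex, because $\psi$ is subharmonic on the fibers, and it is unbounded as $t\to-\infty$.
Thus $S(t)=M(t-1)-M(t)$ is positive for very negative $t$, and $S(t)e^{\tau't}\to0$ as $t\to-\infty$.
Let $t_j$ maximize $S(t)e^{\tau't}$ on $(-\infty,-j]$, and put
\[
\psi_j=\max\{\psi-M(t_j),0\}/S(t_j).
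\]
Summing the inequalities $S(t_j-k)\leq e^{\tau'k}S(t_j)$ gives $(i)$.

The function $\psi_j$ equals $1$ at some point of $\{t=t_j-1\}$.
Apply the sub-mean value inequality at this point, on a polydisc of fixed size in the holomorphic coordinates $(x,\log y)$.
As $j\to\infty$, these coordinates become $C^1$-close to $(z,\log w)$.
Hence, for large $j$, the integral of $\psi_j$ over $\{t_j-2<t<t_j\}$ has a positive lower bound which is independent of the tube.
The mean of $\psi_j$ over a level of $t$ is a convex function of $t$ vanishing for $t\geq t_j$, so it is non-increasing. This gives $(ii)$.
\end{proof}

\subsection{Two lemmata on analytic capacity}

Let $\gamma(E)$ be the analytic capacity of a compact set $E\subset\mathbb C$.
It is classical that $\gamma(E)$ is at most the one-dimensional Hausdorff content of $E$, and that $\gamma(E)\geq\operatorname{diam}(E)/4$ if $E$ is connected.
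Write $\mathcal C\mu(\zeta)=\int(\zeta-\zeta')^{-1}d\mu(\zeta')$.
Let $\gamma_+(E)$ be the supremum of the masses of positive measures $\mu$ on $E$ with $\|\mathcal C\mu\|_{L^\infty(\mathbb C)}\leq1$.

\begin{theorem}[Tolsa \cite{T}]\label{thm:tolsa}
There is an absolute constant $C$ such that
$\gamma(E)\leq C\gamma_+(E)$ and $\gamma(E\cup E')\leq C(\gamma(E)+\gamma(E'))$
for all compact sets $E,E'\subset\mathbb C$.
\end{theorem}

Let $\mathbb D(p,\rho)$ denote the closed disc with center $p$ and radius $\rho$.
Fix a smooth function $\chi_0\geq0$ which vanishes on $[1,\infty)$, such that $\chi_0(|\zeta|^2)$ has integral $1$ over $\mathbb C$.
Given $\sigma>0$, a hat denotes convolution in $\zeta$ with $\sigma^{-2}\chi_0(|\zeta|^2/\sigma^2)$.

\begin{lemma}\label{lem:bad}
Let $\mu$ be a positive measure with compact support, and let $\delta,\sigma>0$.
Let $E$ be the set of points $p$ such that $|\wh{\mathcal C\mu}(p)|\geq\delta$, or $\mu(\mathbb D(p,\rho))\geq\rho$ for some $\rho\geq\sigma$.
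Then $E$ is compact, and $\gamma(E)\leq C(1+\delta^{-1})\mu(\mathbb C)$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
The second condition defines a compact set, whose content is at most $C\mu(\mathbb C)$ by Vitali's covering lemma.
The first defines a compact set which is covered by the four sets
$E_e=\{\operatorname{Re}(e\,\wh{\mathcal C\mu})\geq\delta/2\}$, where $e^4=1$.
If $\mu'$ is a positive measure on $E_e$ with $|\mathcal C\mu'|\leq1$, then
\[
\frac\delta2\,\mu'(E_e)\leq\Bigl|\int\wh{\mathcal C\mu}\,d\mu'\Bigr|
=\Bigl|\int\wh{\mathcal C\mu'}\,d\mu\Bigr|\leq\mu(\mathbb C).
\]
Now apply Theorem \ref{thm:tolsa}.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $E$ be a compact subset of a closed disc $\mathbb D$ of radius at least $\rho$.
If two different components of $\mathbb D\setminus E$ have diameter at least $\rho$, then $\gamma(E)\geq\rho/8$.
\end{lemma}

\begin{proof}
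Since $\mathbb D$ is unicoherent and locally connected, a single component $E'$ of $E$ separates the two given components.
If $\operatorname{diam}E'<\rho/2$, then $E'$ lies in a closed disc of diameter less than $\rho$.
The complement of that disc in $\mathbb D$ is connected and meets both components, which is impossible.
Hence $\gamma(E)\geq\gamma(E')\geq\rho/8$.
\end{proof}

\section{Linearization by means of a plurisubharmonic function}

In this section $\psi$ is a plurisubharmonic function on $V\setminus Y$ which is unbounded from above near $Y$ and is at most $C\dist(\cdot,Y)^{-\tau}$.

\subsection{Obstructions of finite order}

\begin{proposition}\label{prop:finite}
If $n=n(Y,X)$ is finite, then $\tau\geq n$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:type} there is a tube with $B=B_nw^n+O(w^{n+1})$.
The $N^{-n}$-valued form $B_n$ is $\db$-closed by (\ref{eq:int}), and it is not exact by Lemma \ref{lem:type}.
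After a further change of $w$, we may assume that it is harmonic.
Then $\overline{B_n}$ is holomorphic, so $B_n\neq0$ almost everywhere.

Suppose that $\tau<\tau'<n$, and take $t_j,\psi_j$ from Lemma \ref{lem:norm}.
Use the coordinate $\zeta=\log w-t_j=t+\ii\vartheta$, and put $\varepsilon_j=e^{nt_j}$ and $G_0=B_ne^{n\zeta}$.
On compact sets we have $A=o(1)$ and $G=\varepsilon_j(G_0+o(1))$.

We apply \S \ref{sec:levi} to $\psi_j$.
Since the $\psi_j$ are locally uniformly bounded and subharmonic on the fibers, $a$ and $\varphi$ have locally bounded mass.
The same holds for the plurisubharmonic functions $\psi_j^2$, for which the measure $c$ dominates $2\sum_k|\bar Z_k\psi_j|^2$.
Thus (\ref{eq:c}) gives $\bar Z_k\psi_j=O(\varepsilon_j)$ in $L^2_{\rm loc}$.
By (\ref{eq:alpha}), $\alpha=O(\varepsilon_j)$ in $L^1_{\rm loc}$ and
\[
\alpha''=\db\psi_j-\overline{\alpha'}=\db\psi_j+\varepsilon_jG_0\,\partial_\zeta\psi_j+o(\varepsilon_j).
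\]

Let $U_j(t)$ be the integral of $|B_n|^2\psi_j$ over the level $t$, and let $\chi(t)\geq0$ be a test function.
The form $G_0$ is holomorphic in $\zeta$ and satisfies $\db^*G_0=0$. Hence
\begin{align*}
\int\chi\,\langle b'',G_0\rangle&=-\frac12\int\frac{d\chi}{dt}\,\langle\alpha'',G_0\rangle\\
&=\frac{\varepsilon_j}4\int\chi\,e^{2nt}\,(\ddot U_j+2n\dot U_j)\,dt+o(\varepsilon_j),
\end{align*}
where dots denote derivatives in $t$.
On the other hand, Lemma \ref{lem:levi} bounds the modulus of the left hand side by
\[
\Bigl(\int\chi c\Bigr)^{1/2}\Bigl(\int\chi|G_0|^2a\Bigr)^{1/2}+o(\varepsilon_j)
\leq\frac{\varepsilon_j}4\int\chi\,e^{2nt}\,\ddot U_j\,dt+o(\varepsilon_j).
\]
A subsequence of the convex functions $U_j$ converges to a convex function $U$, and we obtain $|\ddot U+2n\dot U|\leq\ddot U$.
In particular $e^{nt}\dot U$ is non-decreasing.
By Lemma \ref{lem:norm}, $U(0)=0$ and $U(-2)>0$, so $\dot U$ is negative somewhere.
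Therefore $U$ grows at least like $e^{-nt}$ as $t\to-\infty$.
This contradicts $U=O(e^{-\tau't})$.
\end{proof}

\subsection{Set-up and notation in the case of infinite type}\label{sec:setup}

For the rest of this section, $n(Y,X)=\infty$ and $N$ is not a torsion bundle.
Let $K$ be the constant of Lemma \ref{lem:norm} for $\tau'=\tau+1$.
We write $x\lesssim y$ if $x\leq Cy$ with $C$ depending only on $Y,\omega,\tau$.
At a step of the iteration indexed by an integer $n$, we write $x\lp y$ if $x\lesssim n^\kappa y$ for an absolute constant $\kappa$.
We choose, in this order, a small constant $\varepsilon_0$, an exponent $P$ which is large compared with all these $\kappa$, and a large lower bound $n_1$ for $n$.

{\it Small divisors.}
Regard $N$ as a point of the flat torus $H^1(Y,\mathbb R)/2\pi H^1(Y,\mathbb Z)$.
Let $\beta_k>0$ be the distance from $N$ to the set of $k$-torsion points.
Then $k\beta_k$ is the distance from $N^k$ to the origin.
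Call $m$ a {\it record} if $\beta_m<\beta_k$ for all $k<m$.
There are infinitely many records, since the torsion points are dense.
If $m$ is a record and $k<m$, then a nearest $k$-torsion point and a nearest $m$-torsion point are distinct, so $2\beta_k\geq\beta_k+\beta_m\gtrsim1/(km)$. Thus
\begin{equation}\label{eq:record}
\beta_k\gtrsim m^{-2}\qquad\text{if $m$ is a record and $k<m$.}
\end{equation}

{\it Norms.}
For forms with values in a unitary flat line bundle, put $\|f\|_j=\|(1+\Delta)^{j/2}f\|_{L^2}$.
These norms are equivalent, uniformly in the bundle, to the Sobolev norms defined by a fixed finite cover of $Y$ by coordinate balls.
Fix $s=d+2$, so that $H^s$ is an algebra contained in $C^1$.
For a section $f$ of $N^{-k}$ we have
\begin{equation}\label{eq:ueda}
\|\partial f\|_s=\|\db f\|_s,\qquad k\beta_k\|f\|_s\lesssim\|d_zf\|_s .
\end{equation}
The equality follows from the K\"ahler identities.
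The inequality is a version of \cite[Lemma 4]{U}.
To see it, integrate $d_zf$ along loops of bounded length which generate $\pi_1(Y)$; this gives $k\beta_k\sup|f|\lesssim\sup|d_zf|$.

For a tensor $F=\sum F_kw^k$ on a tube, put $\|F\|_{(r)}=\sum\|F_k\|_s\,r^k$.
This norm is submultiplicative up to a constant.

{\it Adjustments.}
Put $\eta=n^{-1/2}$.
An {\it $n$-adjustment} replaces a tube of radius $r$ by a tube with fiber coordinate $\tilde w$ and radius $\tilde r$, where
\[
w=\tilde w\,e^{v(z,\tilde w)},\quad v(z,0)=0,\quad
re^{-10\eta}\leq\tilde r\leq re^{-\eta},\quad\|v\|_{(\tilde r)}\leq n^{-3}.
\]
In each adjustment below, $v$ is also this small on the disc of radius $\tilde re^\eta$, so $\tilde w\mapsto w$ is injective by Cauchy's estimate.
Expanding $e^{kv}$ gives
\begin{equation}\label{eq:comp}
\|F(z,\tilde we^v)-F(z,\tilde w)\|_{(\tilde r)}\lesssim\eta^{-1}\|v\|_{(\tilde r)}\|F\|_{(r)},
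\end{equation}
together with the corresponding Lipschitz estimate in $v$.

{\it The initial tube.}
Let $n_1$ be a large record, and take a tube with $B=O(w^{n_1})$.
Apply Lemma \ref{lem:norm} to it, and fix $j$ so large that $r_1=e^{t_j-3}$ satisfies
\[
\|A\|_{(r_1)}\leq\varepsilon_0/2,\qquad\|B\|_{(r_1)}\leq1 .
\]
From now on $\psi$ stands for $\psi_j$.

Every later tube is obtained from this tube of radius $r_1$ by at most four $n_i$-adjustments for each term of a sequence with $n_{i+1}\geq2n_i$.
Since $n_1$ is large, its radius $r$ lies in $[r_1/e,r_1]$, its coordinate $t=\log|w|$ differs from the initial one by less than $1$, and $\|A\|_{(r)}\leq\varepsilon_0$ by (\ref{eq:comp}).
In any such coordinate, let $-\nu(t)$ be the right derivative of the mean of $\psi$ over the level $t$.
Then $\nu$ is non-increasing, and
\begin{equation}\label{eq:slope}
0\leq\psi\lesssim1\ \ \text{for }t>\log r-3,\qquad
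1\lesssim\nu(t)\lesssim1\ \ \text{for }\log r-2<t<\log r .
\end{equation}
The upper bounds follow from Lemma \ref{lem:norm} $(i)$ and convexity.
For the lower bound, note that adjustments only reparametrize the fibers, and that $\psi$ vanishes on the outer part of each fiber of the original tube.
So $2\pi\nu(t)$ is the mass of the fiberwise Laplacian of $\psi$ outside the level $t$, averaged over $Y$.
This is at least the corresponding mass outside the original level $t_j-2$, which is $\gtrsim1$ by Lemma \ref{lem:norm} $(ii)$.

\subsection{The non-resonant step}

\begin{lemma}\label{lem:linear}
Assume that $\beta_k\geq\beta$ for all $k<m$, and that $\|B\|_{(r)}\leq\varepsilon\leq n^{-5}\beta$.
Then after an $n$-adjustment we have $B=O(w^m)$ and $\|B\|_{(\tilde r)}\lesssim\varepsilon$.
\end{lemma}

\begin{proof}
Take $h=\sum_{0<k<m}h_kw^k$ from Lemma \ref{lem:type}. For $k<m$,
\[
\db h_k=-B_k-\sum_{i+j=k}(A_i\,\partial h_j+jB_ih_j).
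\]
By (\ref{eq:ueda}), the quantity $H=\|d_zh\|_{(r)}$ satisfies
\[
\|w\partial_wh\|_{(r)}\lesssim H/\beta,\qquad
H\lesssim\varepsilon+\varepsilon_0H+\varepsilon H/\beta .
\]
Hence $H\lesssim\varepsilon$, $\|h\|_{(r)}\lesssim n^{-5}$ and $\|B+Dh\|_{(r)}\lesssim\varepsilon$.
Put $\tilde w=we^h$.
By (\ref{eq:comp}), the equation $v=-h(z,\tilde we^v)$ for the inverse change of coordinate is solved by contraction on the radius $re^{-\eta}$.
Take $\tilde r=re^{-2\eta}$, and apply (\ref{eq:comp}) to $B+Dh$.
\end{proof}

\subsection{A normal form at a resonance}

The central step of the paper is the following.

\begin{proposition}\label{prop:res}
Assume that $B=O(w^n)$ and $\|B\|_{(r)}\leq1$.
Let $q$ be a record such that $n\leq q<2n$ and $\beta:=\beta_q<n^{-P}$.
Then after an $n$-adjustment we have $\|B\|_{(\tilde r)}\lp\beta$.
\end{proposition}

We construct the adjustment here and prove the estimate in \S \ref{sec:est}.

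Let $N_0$ be a $q$-torsion point nearest to $N$.
Its order is exactly $q$, because $q$ is a record.
There is a real harmonic $1$-form $\xi$ of size $\lesssim\beta$ such that the functions $w_0=w\exp(\ii\int\xi)$ are flat coordinates for $N_0$.
Let $\widetilde Y\to Y$ be the connected cyclic covering of degree $q$ which trivializes $N_0$.
Over $\widetilde Y$, the coordinate $w_0=e^{\zeta_0}$ is a global function, and
\[
B^0:=D\zeta_0=B+\ii(\xi''+A\xi').
\]

On $\widetilde Y$ we normalize the volume to be $1$, write $\Av$ for the integral, and define $\|\cdot\|_j$ as before.
Let $|F|_*$ be the largest of the $H^s$ norms of $F$ on the lifts of our coordinate balls.
Multiplication by $F$ has norm $\lesssim|F|_*$ on $H^j(\widetilde Y)$ for $|j|\leq s$.
Moreover
\[
\|F\|_s\lesssim|F|_*\lp\|F\|_s,\qquad\|F\|_{-s}\lp\Av|F| .
\]
Since $\widetilde Y$ is a connected union of $\lesssim q$ lifted balls, its Poincar\'e constants for functions, in $L^1$ and in $L^2$, are $\lp1$.

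Put $\epsilon=n^{-P/4}$.

\begin{lemma}\label{lem:nf}
On $\{\operatorname{Re}\zeta<\log r-6\eta\}$ there is a change of coordinate $\zeta_0=\zeta+v(z,\zeta)$, equivariant under the covering group, where $v$ is holomorphic in $e^\zeta$ and vanishes at $e^\zeta=0$.
In the coordinates $(z,\zeta)$, the tensors $A$ and $G=D\zeta$ have the following properties.\\
$(i)$ For $j\leq2$, we have $|\partial_\zeta^jv|_*,\,|\partial_\zeta^jG|_*\leq\epsilon^2$ and $|\partial_\zeta^jA|_*\lp1$. Moreover $|A|_*\lesssim\varepsilon_0$.\\
$(ii)$ $\db^*\bigl((1+v_\zeta)G\bigr)=0$.\\
$(iii)$ $G=G^1+G^2$, where $G^1$ is holomorphic in $e^\zeta$ and divisible by $e^{n\zeta}$, and $|G^2|_*\lp\beta$.\\
$(iv)$ $\|G\|_s\lesssim\|G\|_{-s}$ for each $\zeta$.
\end{lemma}

\begin{proof}
Passing from $w$ to $w_0$ multiplies the norm of a $k$-th Taylor coefficient by a factor $\lesssim(1+k\beta)^s\lesssim e^{k\eta}$.
So for $\operatorname{Re}\zeta_0<\log r-2\eta$ we have $|A|_*\lesssim\varepsilon_0$ and $|B^0|_*\lesssim e^{-\sqrt n}+\beta\lesssim n^{-P}$.
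The chain rule gives
\begin{equation}\label{eq:G}
(1+v_\zeta)G=B^0(z,\zeta+v)-\db v-A(z,\zeta+v)\,\partial v .
\end{equation}
Let $R=(\db^*\db)^{-1}\db^*$, with values in the functions of mean zero.
The K\"ahler identities give $\|d_zRF\|_s\lesssim\|F\|_s$, uniformly in $q$.
For each $\zeta$ with $\operatorname{Re}\zeta<\log r-4\eta$, consider the equation
\[
v=R\bigl(B^0(z,\zeta+v)-A(z,\zeta+v)\,\partial v\bigr).
\]
On a ball $\|d_zv\|_s\lesssim n^{-P}$ we have $|v|_*\lp n^{-P}$.
The right hand side maps a suitable such ball into itself.
Its Lipschitz constant for the norm $\|d_zv\|_s$ is $\lesssim\varepsilon_0$, up to a term $\lp n^{-P}$.
Hence there is a unique solution in this ball.
It is holomorphic in $e^\zeta$, equivariant by uniqueness, and smooth by elliptic regularity.
It vanishes at $e^\zeta=0$, because $\xi''$ is harmonic.
Now $(ii)$ holds by construction, and $(i)$ follows from (\ref{eq:G}) and Cauchy's estimates.

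Solve the same equation with $B$ in place of $B^0$, and call the solution $v^1$.
Every iterate starting from $0$ is divisible by $e^{n\zeta}$, hence so is $v^1$.
The contraction estimate gives $\|d_z(v-v^1)\|_s\lesssim\beta$.
Define $(1+v_\zeta)G^1$ to be the right hand side of (\ref{eq:G}) with $B,v^1$ in place of $B^0,v$.
This proves $(iii)$.

Finally, (\ref{eq:int}) expresses $\db G$ as a sum of products of $A$ with $\partial G$ and of $G_\zeta$ with $G$.
Together with $(ii)$, this gives
\[
\|G\|_s\lesssim\|\db G\|_{s-1}+\|\db^*G\|_{s-1}+\|G\|_{-s}
\lesssim(\varepsilon_0+\epsilon^2)\|G\|_s+\|G\|_{-s},
\]
and $(iv)$ follows.
\end{proof}

\subsection{The estimate at a resonance}\label{sec:est}

We keep the coordinates of Lemma \ref{lem:nf} and write $\zeta=t+\ii\vartheta$.
In this subsection $\|\cdot\|$ means $\|\cdot\|_{-s}$.
The function $g(\zeta)=\|G(\cdot,\zeta)\|$ is continuous and subharmonic in $e^\zeta$.

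\begin{lemma}\label{lem:key}
We have $g\lp\beta$ for $t\leq\log r-8\eta$.
\end{lemma}

\begin{proof}
We use the notation $\alpha,\varphi,a,b,c$ of \S \ref{sec:levi} for $\psi$, over $\widetilde Y$.
Put
\[
u=\Av\psi,\qquad \mu=u_{\zeta\bz}=\Av a .
\]
The function $u$ is subharmonic.
By equivariance it has period $2\pi\ii/q$.

\smallskip
{\it Step 1: Choice of a disc.}
Put $\ell=n^{-3/4}$.
By (\ref{eq:slope}) and the pigeonhole principle, the interval $[\log r-8\eta,\log r-7\eta]$ contains an interval $I=(t_0-\ell,t_0+\ell)$ on which $\nu$ varies by $\lesssim n^{-1/4}$.
One period $Q$ of the strip $\{t\in I\}$ then satisfies $\mu(Q)\lesssim n^{-5/4}$.

Let $\lambda$ be the maximum of $g$ on $\{t=t_0\}$, attained at a point $p_0$.
It is enough to prove $\lambda\lp\beta$.
By Lemma \ref{lem:nf} $(iii)$, it suffices to derive a contradiction from the assumption $\lambda>1000\sup_\zeta\|G^2\|$.
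Under this assumption, Schwarz's lemma applied to $G^1$ gives
\begin{equation}\label{eq:small}
g<\lambda/100\qquad\text{for }t\leq t_0-6/n .
\end{equation}

Let $\mu_0$ be the restriction of $\mu$ to $\mathbb D(p_0,30/n)$, and put $\nu_0=\nu(t_0)$.
Since $q<2n$, we have $\mu_0(\mathbb C)\lesssim n^{-5/4}$.
We claim that
\begin{equation}\label{eq:grad}
u_\zeta=-\frac{\nu_0}2+\frac1\pi\,\mathcal C\mu_0+O(n^{-1/4})
\qquad\text{a.e. on }\mathbb D(p_0,20/n).
\end{equation}
Indeed, put $u^1(\zeta)=\frac2\pi\int_Q\log|1-e^{q(\zeta-\zeta')}|\,d\mu(\zeta')$.
Then $u^2=u-u^1$ is harmonic and periodic on the strip, and the means of $|u^2|$ on vertical lines are $\lesssim1$.
Its Fourier expansion shows that $u^2_\zeta$ is constant up to $O(qe^{-q\ell/2})$ on $\mathbb D(p_0,20/n)$.
Taking vertical means, we find that the constant is $-\nu_0/2+O(q\mu(Q))$.
The kernel of $\pi u^1_\zeta$ is $q/(1-e^{q(\zeta'-\zeta)})$.
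For $\zeta\in\mathbb D(p_0,20/n)$, it differs by $O(q)$ from the sum of $1/(\zeta-\zeta'')$ over the translates $\zeta''\in\mathbb D(p_0,30/n)$ of $\zeta'$ by periods.
This proves (\ref{eq:grad}).

\smallskip
{\it Step 2: The function $f$.}
Put
\[
\mathbb D=\mathbb D(p_0,10/n),\quad
\Omega=\{p\in\mathbb D\mid\lambda/100\leq g(p)\leq\lambda/2\},\quad
\sigma=\lambda/\epsilon .
\]
Since $\lambda\lesssim\epsilon^2$, we have $\sigma\lesssim\epsilon$ and $\sigma^2\lesssim\lambda$.
From now on, hats denote convolution at this scale $\sigma$.
Let $\Pi$ be the orthogonal projection of $(1,0)$-forms on $\widetilde Y$ onto the kernel of $\partial^*$.
Define the smooth $H^{-s}$-valued function
\[
f(p)=\Pi\,\wh\alpha'(\cdot,p).
\]

Fix $p\in\Omega$, and put $\mathfrak m=\sigma^{-2}\mu(\mathbb D(p,2\sigma))$.
For a measure $e$, let $[e]$ be $\sigma^{-2}$ times its total variation on $\widetilde Y\times\mathbb D(p,\sigma)$.
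By Lemma \ref{lem:nf} $(i)$ and $(iv)$,
\begin{equation}\label{eq:Gp}
\|G(p)\|_s\lesssim\lambda,\qquad
|G(\zeta)-G(p)|_*\lesssim\lambda\epsilon\quad\text{on }\mathbb D(p,2\sigma).
\end{equation}
So $|G|\lp\lambda$ there, and Lemma \ref{lem:levi} gives
\begin{equation}\label{eq:masses}
[a]\leq\mathfrak m,\qquad[b]\lp\lambda\mathfrak m,\qquad
[\tr d_z\alpha]\lp\lambda^2\mathfrak m .
\end{equation}

\smallskip
{\it Step 3: The gradient of $f$.}
We show that
\begin{equation}\label{eq:df}
\|\nabla f(p)\|\lesssim\lambda\mathfrak m\qquad(p\in\Omega).
\end{equation}
It is important that no power of $n$ is lost here.
Since $\Pi$ kills $\partial\wh\varphi$, the first identity in (\ref{eq:closed}) gives $\|\nabla f\|\lesssim\|\wh b\|$.
The second identity and the $L^1$ Poincar\'e inequality give
\[
\Av|\wh a-\Av\wh a|\lp[b]/\sigma\lp\epsilon\,\mathfrak m .
\]
Let $\theta$ be a form with $\|\theta\|_s\leq1$.
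Then $\Av|\theta|^2\leq1$ and $\sup|\theta|\lp1$.
As $P$ is large, it follows that $\Av(\wh a\,|\theta|^2)\lesssim\mathfrak m$.
In the same way, (\ref{eq:Gp}) gives $\Av\wh{|G|^2a}\lesssim\lambda^2\mathfrak m$, and then $\Av\wh c\lesssim\lambda^2\mathfrak m$ by (\ref{eq:c}).
By Lemma \ref{lem:levi},
\[
|\Av\langle\wh b,\theta\rangle|\lesssim
\bigl(\Av(\wh a\,|\theta|^2)\bigr)^{1/2}\bigl(\Av\wh c+\Av\wh{|G|^2a}\bigr)^{1/2}
\lesssim\lambda\mathfrak m .
\]
This proves (\ref{eq:df}).

\smallskip
{\it Step 4: The size of $f$.}
Let $E_1$ be the set of Lemma \ref{lem:bad} for $\mu_0$, $\sigma$ and $\delta=\nu_0/10$.
Then $\gamma(E_1)\lesssim n^{-5/4}$.
We show that the function $\Phi=2\|f\|/\nu_0$ satisfies
\begin{equation}\label{eq:size}
g/2\leq\Phi\leq2g\qquad\text{on }\Omega\setminus E_1 .
\end{equation}

Let $p\in\Omega\setminus E_1$.
By (\ref{eq:grad}), the number $\varphi_0=\Av\wh\varphi(p)=\wh{u_{\bz}}(p)$ satisfies
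\begin{equation}\label{eq:phi0}
|\varphi_0+\nu_0/2|\leq\nu_0/20 .
\end{equation}
Also $\mathfrak m\leq2/\sigma$, so (\ref{eq:masses}) becomes
\[
[a]\lesssim1/\sigma,\qquad[b]\lp\epsilon,\qquad[\tr d_z\alpha]\lp\lambda\epsilon .
\]

We shall freeze the coefficients of (\ref{eq:alpha}) at $p$.
Let $\chi_1$ be the primitive of $\chi_0$ which vanishes on $[1,\infty)$.
If $F$ is antiholomorphic in $\zeta$ and $e$ is a distribution, integration by parts gives
\begin{equation}\label{eq:freeze}
\wh{Fe}(p)-F(p)\,\wh e(p)
=-\int\chi_1\Bigl(\frac{|\zeta-p|^2}{\sigma^2}\Bigr)\,
\frac{F(\zeta)-F(p)}{\bz-\bar p}\;\partial_\zeta e\;dt\,d\vartheta .
\end{equation}
In the estimates of this step, $A$, $G$ and all convolutions are evaluated at $p$.
We have $\partial_\zeta\alpha=b$ and $\partial_\zeta\varphi=a$.
So the second identity in (\ref{eq:alpha}) yields
\begin{equation}\label{eq:e1}
\|\wh\alpha'+\bar A\wh\alpha''+\bar G\wh\varphi\|
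\lp\sigma^2[b]+\sigma^2\epsilon^2[a]\lp\lambda\epsilon .
\end{equation}

Next write $\wh\alpha'=\partial h_1+f$ and $\wh\alpha''=\db h_2+f_2$, with $\db^*f_2=0$.
The real part of $\wh\alpha$ is exact, so $f_2=-\bar f$.
By the K\"ahler identities, $\tr d_z\wh\alpha$ is a fixed non-zero multiple of $\Delta(h_2-h_1)$.
Hence $\|d_z(h_2-h_1)\|\lp\lambda\epsilon$.
Since $\|\db h_2\|=\|\partial h_2\|$, we obtain
\begin{equation}\label{eq:e2}
\bigl|\,\|\wh\alpha''\|-\|\wh\alpha'\|\,\bigr|\lp\lambda\epsilon .
\end{equation}
As $|A|_*\lesssim\varepsilon_0$, the estimates (\ref{eq:e1}) and (\ref{eq:e2}) imply
\begin{equation}\label{eq:e3}
\|\wh\alpha\|\lp\lambda(\|\wh\varphi\|+\epsilon).
\end{equation}

We now show that $\wh\varphi$ is almost constant on $\widetilde Y$.
Differentiate the second identity in (\ref{eq:alpha}) with respect to $\bz$, and use (\ref{eq:closed}). This gives
\[
\partial\varphi+\bar A\,\db\varphi+\bar A_{\bz}\,\alpha''+\bar G_{\bz}\,\varphi+\bar G\,\varphi_{\bz}
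=(\bar b)'+\bar A(\bar b)'' .
\]
After convolution, the right hand side has norm $\lp\epsilon$.
By (\ref{eq:freeze}), freezing the four coefficients on the left produces errors of norm $\lp\sigma^2[a]$, $\lp\sigma^2[b]$, $\lp\sigma^2\epsilon^2[a]$ and $\lp\sigma\epsilon^2[a]$, respectively.
For the first error, move $\db$ onto the smooth factors and use $H^s\subset C^1$.
For the last one, move $\partial_{\bz}$ onto the kernel in (\ref{eq:freeze}).
All four errors are $\lp\epsilon$.

To bound $\wh{\varphi_{\bz}}=\wh{\psi_{\bz\bz}}$, multiply $\psi$ on each fiber by a cut-off function which equals $1$ on $\mathbb D(p_0,20/n)$ and is supported in $\mathbb D(p_0,30/n)$.
Write the product as the logarithmic potential of its Laplacian.
Since $0\leq\psi\lesssim1$ and $p\notin E_1$, we get
\[
\Av|\wh{\varphi_{\bz}}|\lesssim n^2+\int\frac{d\mu_0(\zeta)}{(|\zeta-p|+\sigma)^2}
\lesssim n^2+\frac1\sigma .
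\]
Thus $\|\bar G\,\wh{\varphi_{\bz}}\|\lp\epsilon$.
Using $\|\partial\wh\varphi\|=\|\db\wh\varphi\|$ and (\ref{eq:e3}), we conclude that
\begin{align*}
\|\wh\varphi-\varphi_0\|&\lp\|d_z\wh\varphi\|
\lesssim\|\partial\wh\varphi+\bar A\,\db\wh\varphi\|\\
&\lp\|\wh\alpha\|+\epsilon^2\|\wh\varphi\|+\epsilon
\lp\epsilon(1+\|\wh\varphi\|).
\end{align*}
Since $|\varphi_0|\lesssim1$, this gives $\|\wh\varphi-\varphi_0\|\lp\epsilon$.

Now (\ref{eq:e1}) becomes
$\|\wh\alpha'+\bar A\wh\alpha''+\varphi_0\bar G\|\lp\lambda\epsilon$.
With (\ref{eq:e2}) it gives $\|\wh\alpha\|\lesssim\lambda$.
By Lemma \ref{lem:nf} $(ii)$, we also have $\|\Pi\bar G-\bar G\|\lesssim\epsilon^2\lambda$.
Applying $\Pi$, we therefore obtain
\[
\|f+\varphi_0\bar G\|\lesssim\varepsilon_0\lambda .
\]
Here $\|\bar G\|=g(p)\geq\lambda/100$ and $\nu_0\gtrsim1$.
As $\varepsilon_0$ is small, (\ref{eq:size}) follows from (\ref{eq:phi0}).

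\smallskip
{\it Step 5: Conclusion.}
By (\ref{eq:df}) and Fubini's theorem,
$\int_\Omega|\nabla\Phi|\lesssim\lambda\,\mu_0(\mathbb C)\lesssim\lambda n^{-5/4}$.
By the coarea formula there is $\lambda'\in(\lambda/50,\lambda/4)$ such that the compact set $E_2=\Omega\cap\{\Phi=\lambda'\}$ has length $\lesssim n^{-5/4}$.
Consider the closed set
\[
S=\{p\in\mathbb D\mid g(p)\geq\lambda/2\}\cup\{p\in\Omega\mid\Phi(p)\geq\lambda'\},
\]
and let $E$ be its boundary relative to $\mathbb D$.
Clearly $E\subset\Omega$.

Let $p\in\Omega\setminus(E_1\cup E_2)$.
If $\Phi(p)>\lambda'$, then $g(p)>\lambda/100$ by (\ref{eq:size}), so $p$ is a relatively interior point of $S$.
If $\Phi(p)<\lambda'$, then $g(p)<\lambda/2$ by (\ref{eq:size}), so $p\notin S$.
Therefore $E\subset E_1\cup E_2$, and Theorem \ref{thm:tolsa} gives
\[
\gamma(E)\lesssim n^{-5/4}.
\]

On the other hand, by the maximum principle, the component of $\mathbb D\cap\{g>\lambda/2\}$ which contains $p_0$ reaches the boundary of $\mathbb D$.
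It lies in $S\setminus E$.
By (\ref{eq:small}), the set $\mathbb D\setminus S$ contains a segment of length $4/n$.
Lemma \ref{lem:sep} now gives $\gamma(E)\geq1/(2n)$.
For large $n$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:res}]
By equivariance, $\tilde w=e^\zeta\exp(-\ii\int\xi)$ is the fiber coordinate of a tube over $Y$.
It satisfies $w=\tilde we^v$ and
\[
D\log\tilde w=G-\ii(\xi''+A\xi').
\]
By Lemmata \ref{lem:nf} and \ref{lem:key}, for $t\leq\log r-8\eta$ we have $|D\log\tilde w|_*\lp\beta$ and $|v|_*\leq\epsilon^2$.
Apply Cauchy's estimates to the Taylor coefficients in $e^\zeta$, and note that $\sum_k(1+k\beta)^se^{-k\eta}\lp1$.
On the radius $re^{-9\eta}$, the norms of $D\log\tilde w$ and $v$ are then $\lp\beta$ and $\lp\epsilon^2$, respectively.
Take $\tilde r=re^{-10\eta}$.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop:infinite}
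If $n(Y,X)=\infty$ and $N$ is not torsion, then $(Y,X)$ is linearizable.
\end{proposition}

\begin{proof}
Say that a tube of radius $r$ is {\it in state $n$} if
\[
B=O(w^n),\qquad\|B\|_{(r)}\leq1,\qquad\beta_k\geq n^{-P}\ \text{ for all }k<n .
\]
By (\ref{eq:record}), the initial tube is in state $n_1$.
We show that at most four $n$-adjustments lead from state $n$ to some state $m\geq2n$.
Note that if $B=O(w^n)$, then shrinking the radius by the factor $e^{-\eta}$ multiplies the norm of $B$ by at most $e^{-\sqrt n}$.

Suppose first that $\beta_k\geq n^{-P}$ for all $k<2n$.
Shrink the radius, and apply Lemma \ref{lem:linear} with $m=2n$.
This leads to state $2n$.

Otherwise, let $q$ be the least integer with $\beta:=\beta_q<n^{-P}$.
It is a record, and $n\leq q<2n$.
Proposition \ref{prop:res} makes the norm of $B$ be $\lp\beta$.
By (\ref{eq:record}), $\beta_k\gtrsim n^{-2}$ for $k<n$.
As $P$ is large, Lemma \ref{lem:linear} applies with $m=n$.
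It restores $B=O(w^n)$, and the norm of $B$ is still $\lp\beta$.
After shrinking the radius, this norm is $\lp e^{-\sqrt n}\beta$, hence at most $n^{-5}\beta$.

Now let $m$ be the next record after $q$, so that $\beta_k\geq\beta$ for all $k<m$.
Lemma \ref{lem:linear} gives a tube with $B=O(w^m)$ on which the norm of $B$ is at most $1$.
By (\ref{eq:record}), $m^{-2}\lesssim\beta<n^{-P}$.
So $m\geq2n$ and $\beta\geq m^{-P}$, and this tube is in state $m$.

We obtain tubes in states $n_i$ with $n_{i+1}\geq2n_i$, as anticipated in \S \ref{sec:setup}.
Let $w^{(i)}$ be their fiber coordinates.
Their radii are at least $r_1/e$, and $|\log(w^{(i+1)}/w^{(i)})|\lesssim n_i^{-3}$.
Thus their images contain a fixed neighborhood of $Y$, on which $\log(w^{(i)}/w^{(1)})$ converges uniformly to a function $h$.
This function is holomorphic on the fibers.
On a smaller neighborhood, $D\log w^{(i)}\to0$ uniformly, because $D\log w^{(i)}$ is uniformly bounded and vanishes to order $n_i$ along $Y$.
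Hence the local functions $w^{(1)}e^h$ are weakly holomorphic on $X$, and therefore holomorphic.
They are defining functions of $Y$ whose ratios are constants of modulus one.
\end{proof}

\section{Applications}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $\psi$ is unbounded from above near $Y$.
By Proposition \ref{prop:finite}, $n(Y,X)=\infty$.
If $N$ is not torsion, then $(Y,X)$ is linearizable by Proposition \ref{prop:infinite}.
If $N$ is torsion, we use Ueda's theorem that a pair of infinite type with torsion normal bundle is linearizable (\cite[Theorem 3]{U}; for arbitrary dimension see \cite[Theorem 1.1]{K2} and \cite[\S 2.2]{K4}).
In both cases we contradict the assumption.
\qed

\subsection{Proof of Theorem \ref{thm:sp}}

Let $f_Y$ be the canonical section of $[Y]$.

The implication $(i)\Rightarrow(ii)$ is well known (see \cite{B}).
If $h_0$ is a flat metric near $Y$, then $-\log|f_Y|^2_{h_0}$ is pluriharmonic off $Y$.
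Its regularized maximum with a large constant extends, as a constant, to a smooth plurisubharmonic function $\psi$ on $X\setminus Y$.
The equation $|f_Y|^2_h=e^{-\psi}$ defines the required metric.
The implication $(ii)\Rightarrow(iii)$ is trivial.

Let $h$ be as in $(iii)$.
Locally $\psi=-\log|f_Y|_h^2$ equals $\phi-\log|y|^2$, where $\phi$ is a plurisubharmonic weight and $y$ defines $Y$.
So $\psi$ is plurisubharmonic off $Y$ and is at most $C-2\log\dist(\cdot,Y)$.
If $(Y,X)$ were not linearizable, Theorem \ref{thm:main} with $\tau=1/2$ would give $\phi\leq\log|y|^2+C'$.
The Lelong number of $h$ along $Y$ would then be at least $1$.
\qed

\subsection{Proofs of the corollaries}

We begin with Corollary \ref{cor:exponent}.
In class $(\beta)$, the function $-\log|f_Y|^2_{h_0}$ shows that $\tau(Y,X)=0$.
In the other two classes, Theorem \ref{thm:main} gives $\tau(Y,X)\geq n(Y,X)$.
In class $(\alpha)$, for each $\tau>n(Y,X)$, Ueda constructed a plurisubharmonic function on a deleted neighborhood of $Y$ which is comparable to $\dist(\cdot,Y)^{-\tau}$ \cite[Theorem 1]{U}.
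This gives the opposite inequality.

For Corollary \ref{cor:compact}, assume that $[Y]$ is not semi-positive, so that $(Y,X)$ is not linearizable.
A closed positive current in the class of $Y$ is the normalized curvature of a singular metric $h$ on $[Y]$.
By Theorem \ref{thm:main}, $-\log|f_Y|^2_h$ extends to a plurisubharmonic function on $X$, which is constant.
By the Poincar\'e--Lelong formula, the current is the integration current along $Y$.
\qed

\section{Problems}

We used polynomial growth only to find arbitrarily small annuli on which $\psi$ satisfies a doubling condition with a fixed constant.
We do not know what happens for faster growth, or for functions which extend across $Y$.

\begin{question}
Let $(Y,X)$ be of class $(\gamma)$.\\
$(i)$ Can a deleted neighborhood of $Y$ carry a plurisubharmonic function which tends to $+\infty$ along $Y$?\\
$(ii)$ Is every plurisubharmonic function on a full neighborhood of $Y$ constant near $Y$?
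\end{question}

Our argument also relies on the fibers of a tube being smooth discs, since analytic capacity is a tool of one complex variable.
It does not treat arbitrary line bundles $L$ as in \cite[Conjecture 1.1]{K3}, and it leaves the following open.

\begin{problem}
Extend Theorems \ref{thm:sp} and \ref{thm:main} to singular divisors with unitary flat normal bundle, and find their counterparts for the submanifolds of higher codimension studied in \cite{K2}.
\end{problem}

\end{document}
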